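\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Fact}[equation]{Fact}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\mathfrak p}
\newcommand{\ga}{\mathfrak a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\bG}{\mathbf G}
\newcommand{\tG}{\widetilde{\mathbf G}}
\newcommand{\bT}{\mathbf T}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Li}{\operatorname{Li}}

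\begin{document}

\title[Shapes of periodic flats]{Density of shapes of periodic flats
in arithmetic locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be an irreducible lattice in a semisimple Lie group of real rank
$r\ge 2$, and assume that $\Ga$ is a congruence lattice or is not cocompact.
We prove that the shapes of the periodic flats of $\Ga$ are dense in the space
of lattices of rank $r$.

The main step is an unconditional density theorem for the lattices of
multiplicative relations, modulo squarefree ideals, among $r$ fixed algebraic
numbers.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General overview}
Let $G$ be a connected semisimple Lie group with trivial center and no compact
factor, and let $\Ga$ be an irreducible lattice in $G$. Let $A=\exp\ga$ be a
maximal connected $\R$-split torus, $MA$ its centralizer with $M$ compact, and
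$r=\dim\ga$. The group of periods of a point $g\in G$ is
$$\La_\Ga(g):=\{Y\in\ga\mid \Ga g\exp(Y)M=\Ga gM\}.$$
When it is a lattice in $\ga$, the orbit $\Ga gA$ projects to an immersed flat
torus $\ga/\La_\Ga(g)$ in the locally symmetric space of $\Ga$. This torus is
called a {\it periodic flat}, and the homothety class of $\La_\Ga(g)$ is its
{\it shape}. After a choice of basis of $\ga$, the shape is a point of the space
$$\cX:=\SL_r(\Z)\backslash\SL_r(\R)$$
of homothety classes of lattices in $\R^r$.

Are the shapes dense in $\cX$ when $r\ge2$? The question goes back to Margulis
and Gromov, see \cite{DS}, \cite{DGL1}. For $\SL_n(\Z)$ it concerns the unit
lattices of totally real orders. David and Shapira \cite{DS} found curves of
limit shapes for cubic orders and conjectured density. Dang, Gargava and Li proved
density for $\SL_3(\Z)$ in \cite{DGL1}, and very recently for $\SL_n(\Z)$ in
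\cite{DGL2}. They list the case of compact homogeneous spaces among the
remaining open problems \cite[\S1.4]{DGL2}.

For $\SL_n(\Z)$ one can start from polynomial families of orders with explicit
units. No such families are available for a general cocompact lattice, or for the
Hilbert modular group of an arbitrary totally real field. In this paper we give
an argument which uses nothing about the units except their multiplicative
independence. It applies to groups of every type over every number field, and to
$S$-arithmetic lattices.

As in \cite{DGL1}, new shapes are produced by passing to commensurable flats.
This replaces a group of units by a congruence subgroup. By Chevalley's theorem
\cite{Ch}, every subgroup of finite index in a group of units {\it contains} a
congruence subgroup. To control a shape, however, one has to know the congruence
subgroup exactly, and a congruence modulo $p$ affects it at all prime factors of
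$p-1$. Most of our work consists in neutralizing the unwanted factors.

\subsection{Main results}

\subsubsection*{{\bf Periodic flats}}
For $r\ge 2$, Margulis' arithmeticity theorem attaches to $\Ga$ a simply
connected absolutely almost simple group $\tG$ over a number field $k$. We call
$\Ga$ a {\it congruence lattice} if it contains the image of a principal
congruence subgroup of $\tG(\cO_k)$.

\begin{Thm}\label{thflat}
Let $\Ga$ be an irreducible lattice in $G$, with $r\ge2$. Assume one of the
following:
\begin{enumerate}
\item $\Ga$ is a congruence lattice;
\item $\Ga$ is not cocompact;
\item the congruence kernel of $\tG$ is central.
\end{enumerate}
Then the shapes of the periodic flats of $\Ga$ are dense in $\cX$.
\end{Thm}

It is enough to use the flats commensurable with a single generic flat. This
stronger statement is Theorem \ref{thS}, which also covers $S$-arithmetic lattices
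acting on products of symmetric spaces and Bruhat--Tits buildings.

Serre's conjecture on the congruence subgroup problem predicts that (3) always
holds. We do not prove density for a lattice satisfying none of the three
conditions. For such a lattice we only have the following.

\begin{Cor}\label{corint}
For every irreducible lattice in $G$, with $r\ge 2$, the closure of the set of
shapes has non-empty interior in $\cX$.
\end{Cor}

\subsubsection*{{\bf Lattices of multiplicative relations}}
Let $L$ be a finite Galois extension of $\Q$ and let $u_1,\dots,u_r\in L^\times$
be multiplicatively independent. For $w\in\Z^r$ write
$u^w=u_1^{w_1}\cdots u_r^{w_r}$. Let $\Sigma$ be any finite set of rational
primes outside which $L$ is unramified and the $u_i$ are units.

A prime ideal $\p$ of $L$ is {\it admissible} if its norm is a prime number
$p\notin\Sigma$. An {\it admissible set} is a finite set $P$ of admissible primes
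with pairwise distinct norms. We put
$$\La_\p:=\{w\in\Z^r\mid u^w\equiv1 \bmod\p\}
\quad\text{and}\quad \La_P:=\bigcap_{\p\in P}\La_\p .$$

\begin{Thm}\label{threl}
Let $r\ge2$. As $P$ runs over the admissible sets, the homothety classes of the
lattices $\La_P$ are dense in $\cX$.
\end{Thm}

For instance, the lattices $\{(a,b)\in\Z^2\mid 2^a3^b\equiv1\bmod n\}$, with $n$
squarefree and prime to $6$, are dense up to scaling. The proof uses neither the
Riemann hypothesis nor Leopoldt's conjecture.

\subsubsection*{{\bf Units of orders}}
For unit lattices, there is no need to vary the field.

\begin{Cor}\label{corunit}
Let $F$ be a number field of unit rank $r\ge 2$ whose only subfields are $\Q$ and
$F$. Then the logarithmic unit lattices of the orders of $F$ are dense in $\cX$.
\end{Cor}

\subsection{Guideline}
In section \ref{secmix} we show that a large Hecke orbit meets a given open subset
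of $\cX$, provided that its base point is not too high in the cusp. This is the
thickening argument of Margulis and of Eskin and McMullen \cite{EM}, with the
injectivity radius kept explicit as in \cite{BO}.

In sections \ref{sectype}, \ref{seccommon} and \ref{sechecke} we find a complete
Hecke orbit among the lattices $\La_P$. We use many primes $p$ for which the
numbers $p-1$ share their unwanted factors, so that the effect of these factors
saturates. The search for many shifted primes dividing one integer goes back to
Prachar, see \cite{APR} and \cite{AGP}.

The base point of this Hecke orbit may be high in the cusp. In section
\ref{seccusp} we show that further congruences either bring it down, or are all
satisfied by one vector of controlled size. In section \ref{secdense} we prove
Theorem \ref{threl}: if the second alternative occurred at $r+1$ successive scales,
it would give $r+1$ linearly independent vectors in $\Z^r$.

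Section \ref{secflat} realizes the lattices $\La_P$ as groups of periods. The
remaining statements of the introduction are proved in section \ref{secapp}.

Up to the end of section \ref{secdense}, the data $L$, $u_i$, $\Sigma$ are fixed.
Implied constants, and the meaning of the word ``large'', may depend on them. The
letter $z$ denotes a large integer, $\cL=\cL_z$ is the set of primes in $(z,2z]$,
and
$$n_z:=\prod_{\ell\in\cL}\ell .$$

\section{The mixing argument}\label{secmix}

Let $\mu$ be the invariant probability measure on $\cX$. For $n$ squarefree and $f$
a function on $\cX$, let $T_nf(\La)$ be the average of $f$ over the sublattices of
index $n$ in $\La$. Then $T_n$ is the product of the $T_\ell$ over the primes
$\ell\mid n$.

\begin{Fact}[\cite{COU}]\label{facthecke}
The norm of $T_\ell$ on the space of functions of mean zero in $L^2(\cX,\mu)$ tends
to $0$ as the prime $\ell$ tends to infinity.
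\end{Fact}

Let $\sys(\La)$ be the length of a shortest non-zero vector of $\La$, after $\La$
has been scaled to covolume one.

\begin{Prop}\label{promix}
Let $\Omega\subset\cX$ be open and non-empty. If $z$ is large in terms of $\Omega$,
then every lattice $\La$ with $\sys(\La)\ge e^{-r\sqrt z}$ has a sublattice of index
$n_z$ whose class lies in $\Omega$.
\end{Prop}

\begin{proof}
Choose a non-empty open set $\Omega'$ and a symmetric neighborhood $V$ of $e$ in
$\SL_r(\R)$ with $\Omega'V\subset\Omega$. Let $x\in\cX$ be the class of $\La$, and
suppose that the conclusion fails. Then $T_{n_z}{\bf 1}_{\Omega'}$ vanishes on
$xV$. For $z$ large, $\cL$ has at least $z/(2\log z)$ elements, and the norm in
Fact \ref{facthecke} is at most $1/2$ for each of them. Hence
\begin{equation}\label{eqmix}
\mu(xV)\,\mu(\Omega')^2\le
\|T_{n_z}({\bf 1}_{\Omega'}-\mu(\Omega'))\|_2^2\le 2^{-z/\log z}.
\end{equation}

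By Minkowski's reduction theory, $x=\Z^rg$ for some $g\in\SL_r(\R)$ with
$\|g\|\ll\sys(\La)^{1-r}$. Thus
$\|g\|\,\|g^{-1}\|\le\|g\|^r\ll e^{r^3\sqrt z}$. If $xh=xh'$, then
$gh'h^{-1}g^{-1}$ is an integral matrix. It follows that $h\mapsto xh$ is injective
on the ball of radius $c\,e^{-r^3\sqrt z}$ around $e$, for a small constant $c>0$.
So $\mu(xV)\gg e^{-r^5\sqrt z}$ for $z$ large, which contradicts \eqref{eqmix}.
\end{proof}

\section{Primes of prescribed type}\label{sectype}

In this section we count primes $\p$ for which we know the leading $\ell$-adic
digit of the condition defining $\La_\p$.

\begin{Def}
Let $\ell$ be a prime, $j\ge1$, and $H$ a subgroup of index $\ell$ in $\Z^r$. An
admissible prime $\p$ of norm $p$ has type $(\ell,j,H)$ if $\ell^j$ is the exact
power of $\ell$ dividing $p-1$ and
$$H=\{w\in\Z^r\mid u^w\text{ is an $\ell$-th power modulo }\p\}.$$
\end{Def}

We write $n_F$ and $D_F$ for the degree and the absolute discriminant of a number
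field $F$. We need three known results, in which all constants are absolute.

\begin{Fact}\label{factcheb}
\begin{enumerate}
\item {\rm \cite[Theorem 1.4]{TZ}} Let $E/F$ be an abelian extension of number
fields with $F\neq\Q$, and let $\sigma\in\Gal(E/F)$. Let $\mathcal Q$ be the largest
norm of the conductor of a character of $\Gal(E/F)$, and
$\Theta:=D_F\mathcal Q\,n_F^{n_F}$. For $x\ge\Theta^{c}$, the number of primes of
$F$ of norm at most $x$ which are unramified in $E$ and have Frobenius element
$\sigma$ is
$$\frac{\Li(x)-\theta\Li(x^\beta)}{[E:F]}
\Big(1+O\big(e^{-c'\log x/\log\Theta}+e^{-\sqrt{c'\log x/n_F}}\big)\Big).$$
Here either $\theta=0$, or $\theta=\pm1$ and $\beta\in(\frac12,1)$ is a zero of the
$L$-function of a real character of $\Gal(E/F)$.
\item {\rm \cite{St}} Let $N\ne\Q$ be Galois over $\Q$, and let $\beta$ be a real
zero of $\zeta_N$ with $1-\beta\le(4\log D_N)^{-1}$. Then $\beta$ is a zero of
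$\zeta_{N'}$ for a quadratic field $N'\subset N$, and $1-\beta\gg 1/D_{N'}$.
\item {\rm \cite[\S1]{Se}} If $F$ is unramified outside a finite set $\Pi$ of
rational primes, then $\log D_F\le n_F\sum_{p\in\Pi}\log(p\,n_F)$.
\end{enumerate}
\end{Fact}

We fix the constants
$$b:=r(n_L+4)+9,\qquad s:=2(b+r+1),$$
and let $q$ be the product of the first $s$ odd primes. We set
$$K:=z^{3r+7},\qquad \cD:=\{\text{positive divisors of }q^{z-1}\},$$
so that $\#\cD=z^s$.

\begin{Lem}\label{lemtype}
Let $z$ be large, $\ell\in\cL$, $[\Z^r:H]=\ell$, $K\le j\le 2K$, $d\in\cD$ and
$\log X\ge z^b$. Then the number of integers $a\in(X,2X]$ such that $a\ell^jd+1$ is
the norm of a prime of type $(\ell,j,H)$ is
$$\gg\frac{X}{z^{r+2}\log X}.$$
\end{Lem}

\begin{proof}
Put $m:=\ell^jd$, so that $\log m\ll K\log z$. Consider the fields
\begin{align*}
F&:=L(\zeta_\ell), & F'&:=L(\zeta_{m\ell}),\\
F_H&:=F\big((u^w)^{1/\ell}: w\in H\big), &
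F_u&:=F(u_1^{1/\ell},\dots,u_r^{1/\ell}),
\end{align*}
and $E:=F_uF'$.

\smallskip
{\it Step 1: the Galois group.} The torsion subgroup of
$L^\times/\langle u_1,\dots,u_r\rangle$ is finite, because the $\Sigma$-units are
finitely generated. So, for $z$ large, $u^w$ is an $\ell$-th power in $L$ only if
$w\in\ell\Z^r$. Moreover, an element of $L$ which is not an $\ell$-th power in $L$
is not one in $F'$. Indeed its $\ell$-th root would generate a Galois extension of
$L$ of degree $\ell$, which would contain $\zeta_\ell$, whereas $[F:L]=\ell-1$. By
Kummer theory, $[E:F']=[F_u:F]=\ell^r$ and $[F_u:F_H]=\ell$. Therefore
\begin{equation}\label{eqgal}
\Gal(E/F_H)=\Gal(F_u/F_H)\times\Gal(F'/F).
\end{equation}
This group is abelian of order at most $m\ell^2$. Ramification at $\ell$ shows that
$F'\ne L(\zeta_m)$. Choose $\sigma=(\sigma_1,\sigma_2)$ with $\sigma_1\ne1$,
$\sigma_2\neq 1$ and $\sigma_2(\zeta_m)=\zeta_m$.

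Let $\mathfrak P$ be a prime of $F_H$ of prime norm $p>X$ with Frobenius element
$\sigma$, and let $\p$ be the prime of $L$ below it. Then $m\mid p-1$ and
$m\ell\nmid p-1$. Since $\mathfrak P$ and $\p$ have the same residue field, $u^w$
is an $\ell$-th power modulo $\p$ for all $w\in H$. Since $\sigma_1\ne1$, this
fails for some $w\in\Z^r$. As $H$ is a maximal subgroup, $\p$ has type
$(\ell,j,H)$.

\smallskip
{\it Step 2: conductors.} We have $n_{F_H}\ll z^r$, and
$\log D_{F_H}\le\log D_{F_u}\ll z^{r+1}\log z$ by Fact \ref{factcheb}(3). The
conductor of a character of the first factor in \eqref{eqgal} has norm at most
$D_{F_u}$. The conductor of a character of the second factor divides $m\ell$. Hence
$\log\Theta\le z^{4r+8}$ for the extension $E/F_H$.

\smallskip
{\it Step 3: the exceptional zero.} Let $N$ be generated over $L(\zeta_{\ell q})$ by
the $\ell$-th roots of all the conjugates of the $u_i$. This field is Galois over
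$\Q$ and abelian over $F_H$. It is ramified only above $\Sigma$ and the divisors of
$\ell q$. So $\log D_N\ll z^{rn_L+1}\log z$, and the quadratic subfields of $N$
have discriminant $O(z)$.

Let $d_0:=\gcd(d,q)$. The degree of $E$ over $F_H(\zeta_{d_0})$ is odd. So a real
character of $\Gal(E/F_H)$ factors through $\Gal(F_H(\zeta_{d_0})/F_H)$, and can be
viewed as a character of $\Gal(N/F_H)$. Thus, if the zero $\beta$ of Fact
\ref{factcheb}(1) is present, it is a zero of $\zeta_N$. Fact \ref{factcheb}(2) then
gives $1-\beta\ge z^{-rn_L-2}$.

\smallskip
{\it Step 4: counting.} For $\log x\ge z^b$, the choice of $b$ gives
$x^{\beta-1}\le e^{-z}$ and $\log x\ge z\log\Theta$. So the count in Fact
\ref{factcheb}(1) is $(1+o(1))\Li(x)/[E:F_H]$ as $z\to\infty$, uniformly in all the
data. Hence $\gg X/(z^2\log X)$ primes of $F_H$ with norm in $(mX+1,2mX+1]$ have
Frobenius element $\sigma$. Only $O(z^r\sqrt{mX})$ of them have non-prime norm, and
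this is negligible since $m\le\sqrt X$. Each rational prime lies below $O(z^r)$ of
them. The lemma now follows from Step 1.
\end{proof}

\section{Shifted primes with common factors}\label{seccommon}

Let $\nu(n)$ be the number of prime factors of $n$, counted with multiplicity. The
aim of this section is to realize all the types attached to $\ell$ by primes $p$
such that the numbers $p-1$, taken together, involve few prime factors other than
$\ell$.

\begin{Prop}\label{procommon}
For $z$ large, there exist positive integers $M_\ell$, for $\ell\in\cL$, and primes
$\p(\ell,j,H)$ of type $(\ell,j,H)$, for $\ell\in\cL$, $K\le j\le2K$ and
$[\Z^r:H]=\ell$, such that
\begin{enumerate}
\item the norm $p$ of $\p(\ell,j,H)$ satisfies $p-1\mid \ell^jM_\ell$;
\item $r\,\nu(M_\ell)<K$;
\item the norms are pairwise distinct and satisfy $z<\log p\le z^{b+r+2}$.
\end{enumerate}
\end{Prop}

We use the upper bound sieve in the following form \cite[Theorems 2.2 and 2.3]{HR}.
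If $m\ne m'$ are positive integers and $\delta:=mm'|m-m'|$, then
\begin{equation}\label{eqsieve}
\#\{a\in(X,2X]: am+1\text{ and }am'+1\text{ are prime}\}
\ll\Big(\frac{\delta}{\varphi(\delta)}\Big)^2\frac{X}{(\log X)^2},
\end{equation}
with an absolute constant.

\begin{proof}[Proof of Proposition \ref{procommon}]
There are at most $z^{r+1}$ pairs $(\ell,H)$. Enumerate them, and attach the number
$X:=\exp(iz^b)$ to the $i$-th pair. Note that $(\log X)^2\le\#\cD$.

Fix a pair. For $a\in(X,2X]$, let $\rho_j(a)$ be the number of $d\in\cD$ such that
$a\ell^jd+1$ is the norm of a prime of type $(\ell,j,H)$. By Lemma \ref{lemtype},
$$\sum_a\rho_j(a)\gg\frac{\#\cD\cdot X}{z^{r+2}\log X}.$$
For $m=\ell^jd$ and $m'=\ell^jd'$ we have
$\delta/\varphi(\delta)\ll\log\log\delta\ll\log z$. We bound the terms $d=d'$
trivially and the others by \eqref{eqsieve}, and get
$$\sum_a\rho_j(a)^2\ll\#\cD\cdot X+\frac{(\#\cD)^2X(\log z)^2}{(\log X)^2}
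\ll\frac{(\#\cD)^2X(\log z)^2}{(\log X)^2}.$$
By the Cauchy--Schwarz inequality, for each $j\in[K,2K]$, the proportion of the
integers $a\in(X,2X]$ with $\rho_j(a)>0$ is at least $z^{-2r-5}$.

Choose $t:=z^{2r+6}$ integers $a_1,\dots,a_t$ in $(X,2X]$, uniformly and
independently. With probability at least $1-(K+1)e^{-z}$, for every $j\in[K,2K]$
one of them satisfies $\rho_j(a)>0$. The expectation of $\nu(a_1\cdots a_t)$ is
$O(t\log\log X)=O(t\log z)$. So there is a choice with the first property and with
$\nu(a_1\cdots a_t)\ll t\log z$. For each $j$, let $\p(\ell,j,H)$ be a prime of type
$(\ell,j,H)$ and norm $a\ell^jd+1$, with $a\in\{a_1,\dots,a_t\}$ and $d\in\cD$.

Let $M_\ell$ be $q^{z-1}$ times the product of the numbers $a_1\cdots a_t$ over the
$O(z^{r-1})$ subgroups $H$ of index $\ell$. Then (1) holds, and
$\nu(M_\ell)\ll z^{3r+5}\log z$ gives (2). The norms attached to one pair are
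distinct, since $p$ determines $j$. They lie in $(X,e^{z^b}X)$, and these intervals
are disjoint for distinct pairs. This proves (3).
\end{proof}

\section{Hecke orbits of relation lattices}\label{sechecke}

It is convenient to work with dual groups. Let $C_\p\subset(\Q/\Z)^r$ be the
annihilator of $\La_\p$. Since $\Z^r/\La_\p$ embeds in $\mathbb F_p^\times$, the
group $C_\p$ is cyclic of order dividing $p-1$. The annihilator of $\La_P$ is
$\sum_{\p\in P}C_\p$.

Suppose that $\p$ has type $(\ell,j,H)$. Composing $w\mapsto u^w$ with a surjection
$\mathbb F_p^\times\to\Z/\ell^j\Z$ gives a map $w\mapsto\langle\xi,w\rangle$ with
$\xi\in\Z^r$. Then
\begin{equation}\label{eqxi}
\begin{gathered}
\text{the $\ell$-part of $C_\p$ is generated by $\xi/\ell^j$,}\\
H=\{w\mid\langle\xi,w\rangle\equiv0\bmod\ell\}.
\end{gathered}
\end{equation}

\begin{Prop}\label{prohecke}
There is an integer $c_1\ge1$ with the following property. For $z$ large, there
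exist admissible sets $R_0\subset R$, with all norms greater than $e^z$, such that
\begin{enumerate}
\item $\log[\Z^r:\La_{R_0}]\le z^{c_1}$;
\item if $Q$ is an admissible set with all norms at most $e^z$, then every sublattice
of index $n_z$ in $\La_{R_0\cup Q}$ equals $\La_P$ for some subset $P$ of the
admissible set $R\cup Q$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $R$ be the set of all the primes given by Proposition \ref{procommon}. Fix
$\ell\in\cL$. For $K\le j\le 2K$, let $B_{\ell,j}$ be the sum of the
prime-to-$\ell$ parts of the groups $C_{\p(\ell,i,H)}$, over all $H$ and
$K\le i\le j$. These groups form an increasing chain in the $M_\ell$-torsion of
$(\Q/\Z)^r$, whose composition length is $r\nu(M_\ell)<K$. So there is
$j_\ell\in(K,2K]$ with
\begin{equation}\label{eqsat}
B_{\ell,j_\ell}=B_{\ell,j_\ell-1}.
\end{equation}
Let $R_0$ consist of the primes $\p(\ell,j,H)$ with $\ell\in\cL$, $K\le j<j_\ell$
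and $H$ arbitrary. Both $\#R$ and the logarithms of the norms are bounded by fixed
powers of $z$. This gives (1).

Let $B$ be the annihilator of $\La:=\La_{R_0\cup Q}$, and let $\ell\in\cL$. We claim
that the $\ell$-part of $B$ is the full $\ell^{j_\ell-1}$-torsion of $(\Q/\Z)^r$. By
\eqref{eqxi}, the primes $\p(\ell,j_\ell-1,H)$ already generate this group, because
their vectors $\xi$ span $\mathbb F_\ell^r$. Conversely, $\ell^{j_\ell}\nmid p-1$ for
every prime of $R_0\cup Q$. This is clear for the primes attached to $\ell$. For those
attached to $\ell'\ne\ell$ it follows from $\nu(M_{\ell'})<K$, and for those of $Q$
from $p\le e^z<\ell^K$. The claim follows.

Now take $\p=\p(\ell,j_\ell,H)$. By \eqref{eqsat}, the prime-to-$\ell$ part of $C_\p$
lies in $B$. Hence
$$B+C_\p=B+\Z\,\xi/\ell^{j_\ell}.$$
By the claim, this group contains $B$ with index $\ell$. It determines the line spanned
by $\xi$ modulo $\ell$, and therefore $H$. So the lattices $\La\cap\La_\p$, as $H$
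varies, are distinct sublattices of index $\ell$ in $\La$. Since $\La$ and $\Z^r$ have
the same number of sublattices of index $\ell$, we obtain all of them.

Finally, a sublattice of index $n_z$ in $\La$ is an intersection of sublattices of
index $\ell$, one for each $\ell\in\cL$. This proves (2).
\end{proof}

\section{Leaving the cusp}\label{seccusp}

We wish to choose the set $Q$ in Proposition \ref{prohecke} so that
$\sys(\La_{R_0\cup Q})$ is not too small. This requires two lemmas. The first one
belongs to the geometry of numbers. Its proof uses the submodularity of covolumes,
as in the work of Stuhler and Grayson \cite{Gr} and in \cite{EMM}.

\begin{Lem}\label{lemdescent}
Let $y\ge2$ and let $\La\subset\Z^r$ have finite index $h$. Let $(\La_i)_{i\in I}$ be
a finite family of subgroups of $\Z^r$ such that each index $[\La:\La\cap\La_i]$ is
$1$ or a prime at most $y$. Then at least one of the following holds:
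\begin{itemize}
\item[(a)] there is $I'\subset I$ with
$\sys\big(\La\cap\bigcap_{i\in I'}\La_i\big)\ge y^{-r}$;
\item[(b)] there is a non-zero $w\in\La\cap\bigcap_{i\in I}\La_i$ with
$\|w\|\le\sqrt r\,h^2$.
\end{itemize}
\end{Lem}

\begin{proof}
Put $\kappa:=\log y$. Let $\La'$ be a subgroup of finite index in $\La$. For a rational
subspace $W\subset\R^r$, let $d(W)\ge0$ be the logarithm of the covolume of
$\La'\cap W$ in $W$, with $d(0)=0$. Set
$$f(W):=\tfrac{\dim W}{r}\,d(\R^r)-d(W)-\kappa\,(\dim W)(r-\dim W)$$
and $\Phi(\La'):=\max_Wf(W)$. Then $f(0)=f(\R^r)=0$ and
$0\le\Phi(\La')\le\log[\Z^r:\La']$. Recall the classical inequality
$d(W\cap W')+d(W+W')\le d(W)+d(W')$. If $W\cap W'$ has codimension $e$ in $W$ and
$e'$ in $W'$, it gives
\begin{equation}\label{eqsuper}
f(W\cap W')+f(W+W')\ge f(W)+f(W')+2\kappa ee'.
\end{equation}

We start from $\La'=\La$ and repeat the following step.

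If $\Phi(\La')<\kappa$, we apply this bound to the lines $W$ and find
$\sys(\La')\ge y^{-r}$. We stop, in case (a).

Suppose that $\Phi(\La')\ge\kappa$. By \eqref{eqsuper}, the subspaces $W$ with
$f(W)>\Phi(\La')-\kappa$ form a chain. This chain is not empty, and contains neither
$0$ nor $\R^r$. Let $W_1$ be its smallest member. Since $f(W_1)>0$, Minkowski's
theorem gives a non-zero $w\in\La'\cap W_1$ with
\begin{equation}\label{eqmink}
\|w\|\le\sqrt r\,[\Z^r:\La']^{1/r}.
\end{equation}
If $w$ lies in every $\La_i$, we stop. Otherwise we choose $i$ with $w\notin\La_i$
and replace $\La'$ by $\La'\cap\La_i$, which has prime index $\lambda\le y$ in $\La'$.

Let us see how $f$ changes. Each member $W$ of the chain contains $w$, so $d(W)$
increases by $\log\lambda$ and $f(W)$ decreases by at least $\frac1r\log\lambda$. For
any other $W$, the value $f(W)$ was at most $\Phi(\La')-\log\lambda$, and it increases
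by at most $(1-\frac1r)\log\lambda$. So $\Phi$ decreases by at least
$\frac1r\log\lambda$, and the quantity
$$\log[\Z^r:\La']+r\,\Phi(\La')$$
does not increase. Hence $[\Z^r:\La']\le h^{r+1}$ throughout, and the process stops.
If it does not stop in case (a), then \eqref{eqmink} gives (b).
\end{proof}

The second lemma provides many primes which detect a given vector. Its proof begins
with the standard count of primes modulo which an element has small order, see
\cite{Ho}.

\begin{Lem}\label{lemdetect}
There is $\eta>0$ with the following property. Let $y$ be large and let $w\in\Z^r$
satisfy $0<\|w\|\le y^{1/6}$. Then there exist a positive integer $a$ and an admissible
set $\cP$ with $\#\cP\ge y^\eta$, such that each $\p\in\cP$ has norm
$$a\lambda_\p+1\in(y/2,y],$$
where $\lambda_\p$ is a prime dividing the order of $u^w$ modulo $\p$.
\end{Lem}

\begin{proof}
There are at least $c\,y/\log y$ primes $p\in(y/2,y]$ which split completely in $L$,
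with $c=c(L)>0$. Choose one $\p$ above each of them.

For $e\ge1$, the number $u^{ew}-1$ is non-zero and has logarithmic height
$O(e\|w\|)$. So it is divisible by $O(e\|w\|)$ admissible primes. Summing over
$e\le y^{1/3}$, we see that $u^w$ has order at most $y^{1/3}$ modulo only
$O(y^{5/6})$ of our primes.

Let $0<\eta<1/8$, and let $m(p)$ be the largest divisor of $p-1$ with no prime factor
above $y^{2\eta}$. We have
$$\sum_{p\le y}\log m(p)=\sum_{\lambda\le y^{2\eta}}\sum_{i\ge1}
\pi(y;\lambda^i,1)\log\lambda\ll\eta y,$$
where $\lambda$ runs over primes and the constant is absolute once $y$ is large in terms
of $\eta$. Here we used the Brun--Titchmarsh inequality for $\lambda^i\le\sqrt y$, and
the bound $\pi(y;\lambda^i,1)\le y/\lambda^i$ otherwise. So $m(p)>y^{1/3}$ for only
$O(\eta y/\log y)$ primes $p\le y$.

Fix $\eta$ small enough. Then for at least $c\,y/(2\log y)$ of our primes, the order of
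$u^w$ exceeds $m(p)$, and so has a prime factor $\lambda_\p>y^{2\eta}$. The integer
$(p-1)/\lambda_\p$ takes at most $y^{1-2\eta}$ values. One value $a$ is therefore taken
at least $y^\eta$ times.
\end{proof}

\section{Density of relation lattices}\label{secdense}

\begin{proof}[Proof of Theorem \ref{threl}]
Suppose that a non-empty open set $\Omega\subset\cX$ contains the class of no lattice
$\La_P$. Put $c_2:=c_1+1$, with $c_1$ as in Proposition \ref{prohecke}. Let $z_1$ be a
large integer and define
$$y_j:=\exp(z_j^{c_2}),\qquad z_{j+1}:=(\log y_j)^2 .$$
Thus $y_i\le e^{\sqrt{z_j}}$ for $i<j$. For $j=1,\dots,r+1$, we construct non-zero
vectors $w_j\in\Z^r$ and admissible sets $\cP_j$ such that
\begin{itemize}
\item[(i)] $\|w_j\|\le y_j^{1/6}$;
\item[(ii)] $w_j\in\La_\p$ for all $\p\in\cP_1\cup\dots\cup\cP_{j-1}$;
\item[(iii)] $\cP_j$ is given by Lemma \ref{lemdetect} for $w_j$ and $y_j$, with an
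integer $a_j$.
\end{itemize}

Assume that this has been done for the indices less than $j$, and write $z=z_j$. The
set $\cP:=\cP_1\cup\dots\cup\cP_{j-1}$, which is empty if $j=1$, is admissible. Its
norms are at most $e^{\sqrt z}$. Let $R_0$ be given by Proposition \ref{prohecke} for
this value of $z$.

For $i<j$, the group $\sum_{\p\in\cP_i}\lambda_\p C_\p$ is killed by $a_i$, so its order
is at most $e^{r\sqrt z}$. It is therefore the sum of at most $2r\sqrt z$ of the groups
$\lambda_\p C_\p$. Let $Q_0\subset\cP$ be the set of the primes selected in this way for
all $i<j$, and put $\La:=\La_{R_0\cup Q_0}$. Then
$$\log[\Z^r:\La]\le z^{c_1}+2r^2z .$$
For every $\p\in\cP$, the annihilator of $\La$ contains $\lambda_\p C_\p$. As $C_\p$ is
cyclic, the index $[\La:\La\cap\La_\p]$ is $1$ or $\lambda_\p$. So Lemma
\ref{lemdescent} applies to the family $(\La_\p)_{\p\in\cP}$, with $y=e^{\sqrt z}$.

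In case (a), there is a set $Q$ with $Q_0\subset Q\subset\cP$ and
$\sys(\La_{R_0\cup Q})\ge e^{-r\sqrt z}$. By Proposition \ref{promix}, some sublattice of
index $n_z$ in $\La_{R_0\cup Q}$ has its class in $\Omega$. By Proposition
\ref{prohecke}(2), this sublattice is of the form $\La_P$, contrary to our assumption.
So (b) holds. It gives a non-zero vector $w_j$ which satisfies (ii) and
$$\log\|w_j\|\le 2z^{c_1}+4r^2z+\log r\le z^{c_2}/6 .$$
This is (i), and we define $\cP_j$ by (iii). The construction is complete.

The vectors $w_1,\dots,w_{r+1}$ are linearly dependent. By Cramer's rule and Hadamard's
inequality, there is a non-trivial relation $\sum e_jw_j=0$ with integers
$|e_j|\le y_{r+1}^{r+1}$. Let $i$ be the least index with $e_i\ne0$. For $\p\in\cP_i$,
property (ii) gives
$$e_iw_i=-\sum_{j>i}e_jw_j\in\La_\p .$$
Hence the order of $u^{w_i}$ modulo $\p$ divides $e_i$, and so does $\lambda_\p$. The
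primes $\lambda_\p$, for $\p\in\cP_i$, are pairwise distinct because the norms
$a_i\lambda_\p+1$ are. Therefore
$$e^{\eta z_1}\log2\le\#\cP_i\cdot\log2\le\log|e_i|\le(r+1)\log y_{r+1}.$$
But $\log y_{r+1}$ is a fixed power of $z_1$. This is a contradiction for $z_1$ large.
\end{proof}

\section{Periodic flats of $S$-arithmetic lattices}\label{secflat}

In this section, $\bG$ is an absolutely simple adjoint group over a number field $k$,
with simply connected cover $\tG$. We let $S$ be a finite set of places of $k$ which
contains the archimedean places, and contains no finite place where $\bG$ is
anisotropic. We assume that
$$r:=\sum_{v\in S}\operatorname{rank}_{k_v}\bG\ge2 .$$
Let $\Ga\subset\bG(k)$ be commensurable with $\bG(\cO_S)$. It is a lattice in
$\bG_S:=\prod_{v\in S}\bG(k_v)$, and it is a congruence lattice if it contains the image
of a principal congruence subgroup of $\tG(\cO_S)$. We refer to \cite{PlR} for standard
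facts on $S$-arithmetic groups.

For $v\in S$, fix a maximal $k_v$-split torus $\mathbf A_v$ of $\bG$, with centralizer
$\mathbf Z_v$. Put
$$Z:=\prod_{v\in S}\mathbf Z_v(k_v),\qquad
\ga:=\bigoplus_{v\in S}\operatorname{Hom}(X^*(\mathbf Z_v)_{k_v},\R)\simeq\R^r .$$
Let $\tau:Z\to\ga$ be the homomorphism given by the maps $\log|\chi|_v$, where $\chi$ is a
$k_v$-character of $\mathbf Z_v$. The group of periods of $g\in\bG_S$ is
$$\La_\Ga(g):=\tau(Z\cap g^{-1}\Ga g).$$
When $S$ is the set of archimedean places, this agrees with the definition in the
introduction.

\begin{Def}
A maximal $k$-torus $\bT$ of $\bG$ is generic if it is $k$-anisotropic, has no
$k$-subtorus other than $1$ and $\bT$, and contains a maximal $k_v$-split torus of $\bG$
for every $v\in S$.
\end{Def}

Generic tori exist. Indeed, by Prasad and Rapinchuk \cite[Theorem 1]{PR1}, there is a
maximal $k$-torus without proper non-trivial $k$-subtori in any prescribed conjugacy
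classes of maximal tori at finitely many places. One prescribes maximally split tori on
$S$, and an anisotropic torus at one further finite place.

Fix a generic torus $\bT$. Fix also $g_0$ in the image of $\tG_S$ which conjugates each
$\mathbf A_v$ into $\bT$.

\begin{Thm}\label{thS}
Assume that $\Ga$ is a congruence lattice, or that the $S$-congruence kernel of $\tG$ is
central. Then the groups $\La_\Ga(\gamma^{-1}g_0)$, for $\gamma\in\tG(k)$, are lattices in
$\ga$ whose homothety classes are dense in $\cX$.
\end{Thm}

Let $L$ be a finite Galois extension of $\Q$ which contains $k$ and splits $\bT$, and put
$\Delta:=\bT(k)\cap\Ga$. We first show that every congruence on the values of the roots is
realized by a conjugation.

\begin{Lem}\label{lemconj}
Under the assumption of Theorem \ref{thS}, the following holds if the finite set $\Sigma$
is large enough. For every admissible set $\{\p_1,\dots,\p_m\}$ and all roots
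$\alpha_1,\dots,\alpha_m$ of $\bT$, there is $\gamma\in\tG(k)$ such that
$$\bT(k)\cap\gamma\Ga\gamma^{-1}=
\{t\in\Delta\mid\alpha_i(t)\equiv1\bmod\p_i\ \text{ for all } i\}.$$
\end{Lem}

\begin{proof}
Let $\mathbb A^S$ be the ring of adeles outside $S$. If $\Ga$ is a congruence lattice, let
$\widehat G:=\tG(\mathbb A^S)$. Otherwise let $\widehat G$ be the completion of $\tG(k)$
for the topology defined by the $S$-arithmetic subgroups. By strong approximation, in both
cases $\tG(k)$ is dense in $\widehat G$ and we have an extension of topological groups
$$1\to C\to\widehat G\xrightarrow{\ \pi\ }\tG(\mathbb A^S)\to1 .$$
The group $C$ is central. It is also finite, since a central congruence kernel is finite
\cite{PR2}. The action of $\bG(k)$ on $\tG(k)$ by conjugation extends continuously to
$\widehat G$. We write it $x\mapsto{}^tx$.

Every small enough compact open subgroup $J\subset\widehat G$ meets $C$ trivially, and is
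such that $J\cap\tG(k)$ maps into $\Ga$. The image has finite index in $\Ga$ and
stabilizes $J$. So $J$ has finitely many translates under $\Ga$. Replacing $J$ by their
intersection, we may assume that $J$ is $\Ga$-stable.

Choose $\Sigma$ so that the following holds for each place $v$ of $k$ above a prime
$p\notin\Sigma$. We have $v\notin S$ and $p\nmid\#C$. The groups $\bG$, $\tG$ and $\bT$ have
good reduction at $v$, and $\Ga\subset\bG(\cO_v)$. The group $\pi(J)$ contains $\tG(\cO_v)$,
and its projection to $\tG(k_v)$ is $\tG(\cO_v)$.

Let $p_i$ be the norm of $\p_i$, and $v_i$ the place of $k$ below $\p_i$. Then
$k_{v_i}=L_{\p_i}=\Q_{p_i}$, so $\bT$ splits at $v_i$. Let $x_i:\Q_{p_i}\to\tG(k_{v_i})$ be
an integral parametrization of the root group of $\alpha_i$. The image of $x_i(\xi)$ in
$\bG(k_{v_i})$ is integral if and only if $\xi\in\Z_{p_i}$.

Since $p_i\nmid\#C$, the restriction of $x_i$ to each subgroup $p_i^{-n}\Z_{p_i}$ has a
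unique lift to a continuous homomorphism into $\widehat G$. These lifts define
$\hat x_i:\Q_{p_i}\to\widehat G$. By uniqueness,
$$\hat x_i(\Z_{p_i})\subset J\quad\text{and}\quad
{}^t\hat x_i(\xi)=\hat x_i(\alpha_i(t)\xi)\quad\text{for } t\in\bT(k).$$
The images of the various $\hat x_i$ commute. Indeed their commutators define
bimultiplicative maps from divisible groups to the finite group $C$.

Put $h:=\prod_i\hat x_i(1/p_i)$. By density, there is $\kappa\in J$ such that
$\gamma:=h\kappa$ lies in $\tG(k)$. For $t\in\bT(k)$, set
$$\delta:=\gamma^{-1}t\gamma\in\bG(k)\quad\text{and}\quad
c:=\gamma^{-1}\cdot{}^t\gamma\in\tG(k).$$
Then $\delta=\bar c\,t$, where $\bar c$ is the image of $c$ in $\bG(k)$, and
\begin{equation}\label{eqc}
c=\kappa^{-1}\,\kappa_t\,{}^t\kappa,\qquad
\kappa_t:=\prod_i\hat x_i\Big(\frac{\alpha_i(t)-1}{p_i}\Big).
\end{equation}

Suppose that $t\in\Delta$ satisfies the congruences. Then $\kappa_t$ and ${}^t\kappa$ lie
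in $J$. So $c\in J$, and $\delta\in\Ga$.

Conversely, suppose that $\delta\in\Ga$. Since $t$ is conjugate to
$\delta\in\bG(\cO_{v_i})$, it lies in the maximal compact subgroup $\bT(\cO_{v_i})$ of
$\bT(k_{v_i})$. Since $\gamma\in x_i(1/p_i)\tG(\cO_{v_i})$, the element
$$x_i(-1/p_i)\,t\,x_i(1/p_i)=x_i\big((\alpha_i(t)-1)/p_i\big)\,t$$
of $\bG(k_{v_i})$ is integral too. So $t$ satisfies the congruences, and $\kappa_t\in J$.
Combining \eqref{eqc} with ${}^\delta\kappa=c\cdot{}^t\kappa\cdot c^{-1}$, we obtain
$c={}^\delta\kappa\cdot\kappa^{-1}\kappa_t\in J$. Hence $t=\bar c^{\,-1}\delta$ lies in
$\Ga$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thS}]
An element of $\bG(k)\cap g_0Zg_0^{-1}$ centralizes a non-trivial subtorus of $\bT$ over
some $k_v$. Its centralizer in $\bT$ is then a $k$-subgroup of positive dimension, hence is
all of $\bT$. So $\bG(k)\cap g_0Zg_0^{-1}=\bT(k)$. Writing
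$\tau_0(t):=\tau(g_0^{-1}tg_0)$, we get
\begin{equation}\label{eqper}
\La_\Ga(\gamma^{-1}g_0)=\tau_0\big(\bT(k)\cap\gamma\Ga\gamma^{-1}\big)
\quad\text{for }\gamma\in\tG(k).
\end{equation}
As $\bT$ is $k$-anisotropic, its $S$-arithmetic subgroups are cocompact lattices in $\bT_S$.
The map $\tau_0:\bT_S\to\ga$ is proper with cocompact image. So $\tau_0$ maps each of these
subgroups onto a lattice of $\ga$, with finite kernel.

Take $\Sigma$ as in Lemma \ref{lemconj}, and so large that no root of unity of $L$ other than
$1$ is congruent to $1$ modulo an admissible prime. Choose an admissible set $\{\p_\beta\}$
indexed by the roots $\beta$ of $\bT$, and let
$$\Delta_0:=\{t\in\Delta\mid\beta(t)\equiv1\bmod\p_\beta\ \text{ for all }\beta\}.$$
This group has finite index in $\Delta$. A torsion element of $\Delta_0$ is killed by all the
roots, so it is trivial because $\bG$ is adjoint. Thus $\Delta_0$ is free abelian, with a basis
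$t_1,\dots,t_r$.

Fix a root $\alpha$. If $t\in\Delta_0$ and $\alpha(t)=1$, then the Zariski closure of
$\langle t\rangle$ is a proper $k$-subgroup of $\bT$. It is therefore finite, and $t=1$. So the
numbers $u_i:=\alpha(t_i)\in L^\times$ are multiplicatively independent. Add the norms of the
$\p_\beta$ to $\Sigma$, and let $\iota:\R^r\to\ga$ be the linear isomorphism which sends the
standard basis to $(\tau_0(t_i))$.

Let $P$ be an admissible set. Apply Lemma \ref{lemconj} to the pairs $(\p_\beta,\beta)$ together
with the pairs $(\p,\alpha)$ for $\p\in P$. By \eqref{eqper}, we obtain $\gamma\in\tG(k)$ with
$$\La_\Ga(\gamma^{-1}g_0)=\iota(\La_P).$$
The conclusion follows from Theorem \ref{threl}.
\end{proof}

\section{Applications and examples}\label{secapp}

\begin{proof}[Proof of Theorem \ref{thflat}]
By the arithmeticity theorem \cite[Chapter IX]{Ma}, there are $k$ and $\bG$ as in section
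\ref{secflat}, with $S$ the set of archimedean places, such that $G$ is the identity component
of the product of the non-compact factors of $\bG_S$ and $\Ga$ is commensurable with
$\bG(\cO_k)$. Since $\bG$ is adjoint, the commensurator of $\bG(\cO_k)$ is $\bG(k)$, so
$\Ga\subset\bG(k)$. In case (2) the group $\bG$ is $k$-isotropic, and the congruence kernel is
central by Raghunathan's theorem \cite{Ra}, see also \cite{PR2}. So Theorem \ref{thS} applies
in all three cases. The points $\gamma^{-1}g_0$ project to $G$, because $\tG_S$ is connected.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corint}]
The group $\Ga$ has compact closure in $\bG(\mathbb A^S)$, so it normalizes a congruence subgroup
of $\tG(k)$. Hence $\Ga$ has finite index, say $m$, in a congruence lattice $\Ga_1$. For all $g$,
the index of $\La_\Ga(g)$ in $\La_{\Ga_1}(g)$ is at most $m$.

Let $Y\subset\operatorname{GL}_r(\R)$ be the inverse image of the closure of the set of shapes of
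$\Ga$. Let $\Z^r\delta_1,\dots,\Z^r\delta_n$ be the sublattices of index at most $m$ in $\Z^r$.
The closed set $\bigcup_i\delta_i^{-1}Y$ contains the inverse image of every shape of $\Ga_1$. By
Theorem \ref{thflat} it is all of $\operatorname{GL}_r(\R)$. So $Y$ has non-empty interior.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corunit}]
Let $L$ be the Galois closure of $F$, and let $\sigma\ne\sigma'$ be two embeddings of $F$ in $L$.
They agree only on $\Q$. So the kernel of
$\varepsilon\mapsto\sigma(\varepsilon)/\sigma'(\varepsilon)$ on $\cO_F^\times$ is $\{\pm1\}$.
This is also the torsion subgroup of $\cO_F^\times$, since a cyclotomic field of degree greater
than $2$ has a proper subfield other than $\Q$. Let $u_1,\dots,u_r$ be the images of a system of
fundamental units. For an admissible set $P$, the ring
$$\{x\in\cO_F\mid\sigma(x)\equiv\sigma'(x)\bmod\p\ \text{ for all }\p\in P\}$$
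is an order of $F$. In the basis of fundamental units, its unit group modulo $\pm1$ is $\La_P$.
Now apply Theorem \ref{threl}.
\end{proof}

We end with three cases of Theorem \ref{thS}.

\medskip
\noindent{\bf Hilbert modular varieties.}
Let $k$ be totally real of degree $r\ge2$, and $\Ga=\operatorname{PSL}_2(\cO_k)$. Every totally
real quadratic extension of $k$ gives a generic torus. So the periodic flats attached to any one
such extension have dense shapes.

\medskip
\noindent{\bf Division algebras.}
Let $D$ be a central division algebra of degree $n\ge3$ over $\Q$ which splits over $\R$. The
units of reduced norm one in an order of $D$ form a cocompact congruence lattice in $\SL_n(\R)$,
and the shapes of its periodic flats are dense. When $n$ is prime, every totally real maximal
subfield of $D$ gives a generic torus.

\medskip
\noindent{\bf Finite quotients of buildings.}
Suppose that $\bG$ is anisotropic at all archimedean places, and that $\Ga$ is a torsion-free
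congruence lattice. The quotient by $\Ga$ of the product of the buildings of $\bG$ at the finite
places of $S$ is then a finite complex of dimension $r\ge 2$. Every flat torus of dimension $r$
is, up to scaling, a limit of flat tori immersed in this complex.

\end{document}
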